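\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,tikz}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{introremark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\q}{\mathfrak q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sK}{\mathsf K}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\title[Prescribed eigenvalues on thin planar networks]{Prescribed eigenvalues and multiplicities\\ on thin planar networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which finite sequences occur as the first Neumann
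eigenvalues of a smooth bounded connected planar domain. The known
bounds on multiplicities are the only restriction: the first eigenvalue
is zero and simple, the second has multiplicity at most three, and an
eigenvalue that first occurs at an index $k\geq3$ has multiplicity at
most $k$. All these bounds can be attained at once, at arbitrary values.
This completes in the plane a theorem of Colin de Verdi\`ere, which
there covers simple eigenvalues. The same sequences, increased by any
large constant, are the first Dirichlet eigenvalues of a disk with
finitely many round holes.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

We study which finite sequences can be the lowest eigenvalues of a
planar membrane. Repeated values are allowed, and they are the whole
difficulty.

Let $\Omega\subset\R^2$ be a bounded connected domain with smooth
boundary. We number its Neumann eigenvalues $\mu_k(\Omega)$ and its
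Dirichlet eigenvalues $\lambda_k(\Omega)$ from $k=1$, with multiplicity,
so that $\mu_1(\Omega)=0$. To describe the sequences that occur as
spectra is a basic problem of inverse spectral theory
\cite[Section~1.1]{Zel}. For finitely many Neumann eigenvalues in
dimension at least three it was solved by Colin de Verdi\`ere
\cite{CdV87}: every sequence $0=\nu_1<\nu_2\leq\dots\leq\nu_N$ begins
the Neumann spectrum of a Euclidean domain. In the plane his theorem
covers strictly increasing sequences. Hempel, Kriecherbauer and
Plankensteiner \cite{HKP}, following Hempel, Seco and Simon \cite{HSS},
prescribed the essential spectrum together with part of the discrete
spectrum. An account of these results is given in \cite{BK}.

In the plane, multiplicities are restricted by topology. After the work
of Cheng \cite{Cheng}, Nadirashvili \cite[Theorem~2]{Nad} proved that
the $k$th Dirichlet or Neumann eigenvalue has multiplicity at most
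$2k-1$; see also \cite{KKP}. In particular the second has multiplicity
at most three, and a Dirichlet example with equality appears in
\cite{HHN}. Hoffmann-Ostenhof, Michor and Nadirashvili \cite{HMN} and
B\'erard and Helffer \cite{BH} lowered the bound by a constant for
$k\geq3$. The optimal bound was found recently by Chen, Long and Zhang
\cite[Theorem~1.1]{CLZ}: on a smooth bounded connected planar domain,
the $k$th Dirichlet or Neumann eigenvalue has multiplicity at most $k$
for every $k\geq3$. They also show that their bound is attained.

These results concern one eigenvalue at a time. They leave open whether
a large multiplicity at one place restricts the multiplicities or the
positions of the other eigenvalues. We show that it does not.

Let $E_1<\dots<E_r$ be real numbers and $m_1,\dots,m_r$ positive
integers. Put
\[
 N=m_1+\dots+m_r,\qquad k_j=1+m_1+\dots+m_{j-1}.
\]
Let $\nu_1\leq\dots\leq\nu_N$ be the sequence in which $E_j$ is repeated
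$m_j$ times. Thus $E_j$ first occurs at the index $k_j$. We call the
multiplicities \emph{admissible} if
\begin{equation}\label{eq:admissible}
 m_1=1,\qquad m_2\leq3,\qquad m_j\leq k_j\quad(j\geq3).
\end{equation}

\begin{theorem}\label{thm:neumann}
There is a bounded connected planar domain $\Omega$ with $C^\infty$
boundary such that
\[
 \mu_k(\Omega)=\nu_k\qquad(1\leq k\leq N)
\]
if and only if $E_1=0$ and the multiplicities are admissible. In that
case one can also require $\mu_{N+1}(\Omega)>\nu_N$.
\end{theorem}

\begin{introremark}
Necessity follows from the bounds of \cite{Nad} and \cite{CLZ} quoted
above. What we prove is sufficiency, and the proof uses neither bound.

For example, the multiplicities $1,3,5,10,20,40,\dots$, which are
maximal at every step, occur for arbitrarily many steps and at arbitrary
positive values $E_2<E_3<\cdots$. So does every initial segment of the
spectrum of the round two-sphere.
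\end{introremark}

Dirichlet eigenvalues obey universal inequalities, such as those of
Payne, P\'olya and Weinberger \cite{PPW}, and cannot be prescribed
freely. Our second result says that their differences can. We write $\D$
for the unit disk.

\begin{theorem}\label{thm:dirichlet}
Suppose that the multiplicities are admissible. For every sufficiently
large $\Lambda$ there is a domain $\Omega$, obtained from $\D$ by
removing finitely many disjoint closed disks contained in it, such that
\[
 \lambda_k(\Omega)=\nu_k+\Lambda\quad(1\leq k\leq N),\qquad
 \lambda_{N+1}(\Omega)>\nu_N+\Lambda.
\]
\end{theorem}

Hence \eqref{eq:admissible} also describes exactly the multiplicities
of the first $r$ distinct Dirichlet eigenvalues of smooth connected
planar domains. In both theorems the number of holes depends on the
data. We make no claim about domains of a fixed topological type.

Our thin domains follow the work of Liu and Zhang \cite{LZ} on P\'olya's
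inequalities. They build a domain from junctions and thin strips, and
control its counting function by cutting it where the pieces meet. Their
chains are so long that a gain proportional to the length outweighs the
bounded losses at the junctions. Length plays a similar role in our exact
counts. Our chains consist of junctions tuned above $E_r$, so that waves
decay exponentially along them. The decay rates at $E_1,\dots,E_r$ can
be varied independently in a fixed range. A chain of length $n$
therefore has a margin of order $n$ in the logarithm of its transmission
at each of these energies. This allows one planar graph to act as $r$
unrelated networks.

To obtain multiplicity $m_j$, we tune $m_j$ junctions to $E_j$ and
prevent them from interacting. Their interaction is carried by two
matching families of paths. Each path of the second family passes
through a junction tuned to a lower energy, which reverses its sign.
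This requires $m_j-1$ lower junctions, and exactly $k_j-1$ are available.

Several other ingredients are classical. The passage from graphs to
domains, and the use of Arnold's transversality \cite{Arn} to keep
multiple eigenvalues exact, are due to Colin de Verdi\`ere
\cite{CdV87,CdV88}. Triangular systems of path sums are familiar from
total positivity \cite{FZ}. The simulation of a potential by small holes
goes back to Rauch and Taylor \cite{RT} and to Cioranescu and Murat
\cite{CM}. We give proofs of the forms needed here.

Section~\ref{sec:prelim} reduces the problem to families of matrices.
Section~\ref{sec:chains} constructs the chains, and
Section~\ref{sec:grid} the cancelling paths. They are combined in
Section~\ref{sec:assembly}. Theorem~\ref{thm:neumann} is proved in
Section~\ref{sec:networks} and Theorem~\ref{thm:dirichlet} in
Section~\ref{sec:perforated}. From now on the numbers $E_j$ and the
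admissible multiplicities $m_j$ are fixed.

\section{Preliminaries}\label{sec:prelim}

\subsection{Counting functions and reduced forms}
Let $\q$ be a bounded quadratic form on a real Hilbert space $H$. Its
\emph{index} is the largest dimension of a subspace on which it is
negative definite. Its \emph{nullity} is the dimension of the radical of
the associated bilinear form. We call the pair (index, nullity) the
\emph{type} of $\q$, and use the same word for symmetric matrices.

For the form $\int_\Omega(|\nabla u|^2-Eu^2)$ on $H^1(\Omega)$ or
$H_0^1(\Omega)$, the index is the number of eigenvalues below $E$ and
the nullity is the multiplicity of $E$. So the first $N$ eigenvalues are
$\nu_1,\dots,\nu_N$, and the next one is larger, exactly when this form
has type $(k_j-1,m_j)$ at $E=E_j$ for every $j$.

Let $\cL:H\to\R^n$ be bounded, linear and surjective, and suppose that
$\q$ is coercive on $\ker\cL$. The \emph{reduced form} is
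\begin{equation}\label{eq:reduced}
 R(f)=\min\{\q(u):\cL u=f\},\qquad f\in\R^n.
\end{equation}
The minimizers form a complement of $\ker\cL$ which is $\q$-orthogonal
to it. Hence $R$ is a quadratic form of the same type as $\q$. It
depends continuously on $\q$ in the norm topology.

If a symmetric matrix $M$ is indexed by a disjoint union $A\cup A'$ and
$M_{A'A'}$ is invertible, \emph{eliminating} $A'$ gives the Schur
complement
\[
 S=M_{AA}-M_{AA'}M_{A'A'}^{-1}M_{A'A}.
\]
Elimination may be carried out in stages, and $M$ is congruent to
$S\oplus M_{A'A'}$. In particular, if $S=0$, then $M$ has nullity $|A|$
and the same index as $M_{A'A'}$.

\subsection{Stable families}
Let $B$ be a closed Euclidean ball, and let $R=(R_1,\dots,R_r)$ be a
continuous map from $B$ to $r$-tuples of symmetric matrices of a fixed
size. We call $R$ \emph{stable} if there is $\eta>0$ with the following
property. For every continuous $R'$ with $\sup_B\|R'-R\|<\eta$, there is
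$\xi\in B$ such that
\begin{equation}\label{eq:target}
 R'_j(\xi)\text{ has type }(k_j-1,m_j)\qquad(1\leq j\leq r).
\end{equation}
A stable family satisfies \eqref{eq:target} itself at some point. By the
triangle inequality, every continuous family sufficiently close to a
stable one is stable. Stability is also preserved by congruence with a
continuous family of invertible matrices. We shall obtain it from the
following lemma.

\begin{lemma}\label{lem:brouwer}
Let $F$ be a $C^1$ map from a neighborhood of $\xi_0\in\R^n$ to $\R^n$,
with $F(\xi_0)=0$ and $DF(\xi_0)$ invertible. For every sufficiently
small closed ball $B$ centered at $\xi_0$ there is $\eta>0$ such that
every continuous $\widetilde F:B\to\R^n$ with $|\widetilde F-F|<\eta$
has a zero.
\end{lemma}

\begin{proof}
If $B$ is small, the map $\xi\mapsto\xi-DF(\xi_0)^{-1}F(\xi)$ sends $B$
into the concentric ball of half the radius. For small $\eta$ the same
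map with $\widetilde F(\xi)$ in place of $F(\xi)$ sends $B$ into itself,
and Brouwer's theorem gives a fixed point.
\end{proof}

\section{Long chains}\label{sec:chains}

A \emph{chain} between two vertices $v,v'$ is a path of new vertices.
It carries a symmetric tridiagonal matrix $\sK$ with negative entries
next to the diagonal. Its first vertex is joined to $v$, and its last
vertex to $v'$, by entries $-\kappa<0$.

Suppose that $\sK-E$ is positive definite. Eliminating the chain at the
energy $E$ creates an entry $-t(E)$ between $v$ and $v'$, where the
\emph{transmission} is
\[
 t(E)=\kappa^2\,\bigl((\sK-E)^{-1}\bigr)_{\mathrm{first},\mathrm{last}}.
\]
It also changes the diagonal entries at $v$ and $v'$, by at most
$\kappa^2\|(\sK-E)^{-1}\|$.

\begin{lemma}[Independent transmissions]\label{lem:chain}
There are $\gamma_1,\dots,\gamma_r>0$ and $c_0>0$ with the following
property. For every $n\geq1$ and every $y\in[-c_0,c_0]^r$ there is a
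chain with $rn$ vertices, depending continuously on $y$, such that
\[
 \sK\geq E_r+1,\qquad \kappa^2\leq e^{-n},\qquad
 t(E_j)=e^{-n(\gamma_j+y_j)}\quad(1\leq j\leq r).
\]
\end{lemma}

\begin{proof}
\step{Step 1: prescribe the determinants.}
Fix distinct numbers $\omega_1^0,\dots,\omega_r^0>E_r+4$. For
$|\omega-\omega^0|\leq1$ and $0<\beta\leq1$, let $\sK_n(\omega)$ be the
tridiagonal matrix with $-\beta$ next to the diagonal, and with each
$\omega_i$ repeated $n$ times on the diagonal. Its off-diagonal part has
norm at most $2\beta$, so $\sK_n(\omega)\geq E_r+1$. Define maps into
$\R^r$ by
\[
 \Phi_n(\omega)_j=\frac1n\log\det(\sK_n(\omega)-E_j),\qquad
 \Phi(\omega)_j=\sum_{i=1}^r\log(\omega_i-E_j).
\]
The formula $d\log\det X=\operatorname{tr}(X^{-1}dX)$ and the resolvent
identity give
\[
 |(\Phi_n-\Phi)_j|\leq2r\beta,\qquad
 |\partial_{\omega_i}(\Phi_n-\Phi)_j|\leq2\beta,
\]
for every $n$. The matrix $D\Phi(\omega^0)$ has entries
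$(\omega_i^0-E_j)^{-1}$. It is a Cauchy matrix, hence invertible.
Choose a small ball about $\omega^0$, and then $\beta$ and $c_0$ small.
For all $n$ and all $y\in[-c_0,c_0]^r$, the map
\[
 \omega\longmapsto\omega-D\Phi(\omega^0)^{-1}
   \bigl(\Phi_n(\omega)-\Phi(\omega^0)-y\bigr)
\]
is then a contraction of this ball with constant at most $1/2$. Its
fixed point depends continuously on $y$ and satisfies
$\Phi_n(\omega)=\Phi(\omega^0)+y$.

\step{Step 2: compute the transmissions.}
Take $\sK=\sK_n(\omega)$ and $\kappa^2=\beta e^{-n}$. By Cramer's rule,
\[
 t(E_j)=\frac{\kappa^2\beta^{rn-1}}{\det(\sK-E_j)}
 =e^{-n(\gamma_j+y_j)},\qquad
 \gamma_j=1+r\log\frac1\beta+\Phi(\omega^0)_j>0.\qedhere
\]
\end{proof}

For the rest of the paper we fix $\delta>0$ such that
\begin{equation}\label{eq:delta}
 \delta\gamma_j\leq c_0/2\qquad(1\leq j\leq r).
\end{equation}

\section{Cancellation in a square grid}\label{sec:grid}

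\subsection{The grid and its signed walks}
Let $\Gamma$ be the square grid on $\{1,\dots,N\}^2$. The first
coordinate is the column and the second is the row. We divide the $N$
diagonal vertices into sets $A_1,\dots,A_r$ with $|A_j|=m_j$, and write
$A_{<j}=A_1\cup\dots\cup A_{j-1}$.

The order along the diagonal is chosen inductively. The $k_j-1$ points
of $A_{<j}$ leave $k_j$ gaps, the two ends included. If $m_j\leq k_j$,
insert the points of $A_j$ into distinct gaps. Then a point of $A_{<j}$
lies between any two points of $A_j$. The only other admissible case is
$j=2$, $m_2=3$. In that case put one point of $A_2$ before the point of
$A_1$ and two after it.

Give the length $X_t$ to all edges between the columns $t$ and $t+1$,
and the length $Y_u$ to all edges between the rows $u$ and $u+1$. These
are positive integers. They all equal $1$ unless $m_2=3$, in which case
they are chosen in Lemma~\ref{lem:triple}. We call them the \emph{base
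lengths}, and write $n_e$ for the base length of $e$ and $d$ for the
resulting distance. A path is \emph{increasing} if each step goes up or
to the right. If $b$ lies above and to the right of $a$, the walks from
$a$ to $b$ of base length $d(a,b)$ are exactly the increasing paths.

Fix $j$ and distinct $a,b\in A_j$. A walk from $a$ to $b$ is
\emph{allowed} if none of its interior vertices lies in $A_j$. Its sign
$\sgn\pi$ is $(-1)^n$, where $n$ counts its visits to $A_{<j}$. Given
edge lengths $\ell_e$, let $\Pi_{ab}$ be the set of shortest allowed
walks, and define the polynomial
\begin{equation}\label{eq:P}
 P_{ab}(w)=\sum_{\pi\in\Pi_{ab}}\sgn\pi\prod_{e\in\pi}w_e
\end{equation}
in the edge weights $w=(w_e)$. We write $\mathbf1$ for the weights that
are all equal to one.

\begin{proposition}\label{prop:grid}
For each $j$ there are lengths $\ell_e\in[n_e,(1+\delta)n_e]$ and a set
$\cK$ of $\binom{m_j}2$ edges such that
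\begin{equation}\label{eq:cancel}
 P_{ab}(\mathbf1)=0\quad\text{for all }\{a,b\}\subset A_j,\qquad
 \det\Bigl(\frac{\partial P_{ab}}{\partial w_e}(\mathbf1)
       \Bigr)_{\{a,b\}\subset A_j,\ e\in\cK}\neq0.
\end{equation}
\end{proposition}

For $m_j=1$ there is nothing to prove. The other cases are the next two
lemmas, illustrated in Figure~\ref{fig:grid}.

\subsection{Two matching networks}

\begin{lemma}\label{lem:regular}
Proposition~\ref{prop:grid} holds if $2\leq m_j\leq k_j$, for any
choice of the $X_t$ and $Y_u$.
\end{lemma}

\begin{proof}
\step{Step 1: the subgraph.}
Put $m=m_j$ and list the points of $A_j$ as $a_i=(p_i,p_i)$, with
$p_1<\dots<p_m$. For $i<m$ choose $z_i=(s_i,s_i)\in A_{<j}$ with
$p_i<s_i<p_{i+1}$. Let $H$ be the union of the following, for all $i<m$
and $l>1$:
\begin{itemize}
\item the \emph{upper network}: the vertical segments from $a_i$ to
$(p_i,p_m)$ and the horizontal segments from $(p_1,p_l)$ to $a_l$;
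\item the \emph{lower network}: the horizontal segments from $z_i$ to
$(p_m,s_i)$ and the vertical segments from $(p_l,s_1)$ to $a_l$;
\item the \emph{hooks}, which go right from $a_i$ to $(s_i,p_i)$ and
then up to $z_i$.
\end{itemize}
A hook meets the rest of $H$ only at its endpoints. The only diagonal
vertices in $H$ are the $a_i$ and the $z_i$. Put $\ell_e=n_e$ on $H$ and
$\ell_e=(1+\delta)n_e$ elsewhere. For $i<l$, a walk from $a_i$ to $a_l$
has length at least $d(a_i,a_l)$, with equality exactly when it is an
increasing path in $H$.

\step{Step 2: cancellation.}
An allowed increasing path in $H$ from $a_i$ to $a_l$ starts either
upwards or to the right. In the first case it stays in the upper network
and has sign $+1$. In the second it follows the hook to $z_i$, then
stays in the lower network, and has sign $-1$.

The segments of the upper network meet at the points $(p_g,p_h)$, and
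those of the lower network at the points $(p_h,s_g)$, where $g<h$ in
both cases (we disregard the diagonal). Label these points by $(g,h)$.
In either network a path from $a_i$ to $a_l$ is determined by its
sequence of labels. The sequences that occur are those which start at
$(i,i+1)$, end at $(l-1,l)$, increase one entry by $1$ at each step, and
keep $g<h$. So both signs occur equally often, and
$P_{a_ia_l}(\mathbf1)=0$.

\step{Step 3: the Jacobian.}
For $g<h$ let $e_{gh}$ join $(p_g,p_h-1)$ to $(p_g,p_h)$, and let $\cK$
consist of these edges. They lie in the upper network. An increasing
path from $a_i$ to $a_l$ can use $e_{gh}$ only if $i\leq g<h\leq l$.
The path which goes up from $a_i$ and then right to $a_l$ uses $e_{il}$.
If the pairs are ordered by the difference of their entries, the
Jacobian in \eqref{eq:cancel} is therefore triangular with positive
diagonal.
\end{proof}

\begin{figure}[htbp]
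\centering
\begin{tikzpicture}[scale=.75,font=\small]
 \draw[black!20] (1,1) grid (5,5);
 \draw[very thick] (1,1)--(1,5)--(5,5) (1,3)--(3,3)--(3,5);
 \draw[very thick] (2,2)--(5,2)--(5,5) (3,2)--(3,3) (4,4)--(5,4);
 \draw[very thick,dashed] (1,1)--(2,1)--(2,2) (3,3)--(4,3)--(4,4);
 \foreach \t/\n in {1/1,3/2,5/3}
   {\fill (\t,\t) circle (3.5pt); \node[above left] at (\t,\t) {$a_\n$};}
 \foreach \t/\n in {2/1,4/2}
   {\draw[fill=white] (\t,\t) circle (3.5pt); \node[above left] at (\t,\t) {$z_\n$};}
 \begin{scope}[shift={(8,1)}]
  \foreach \x in {0,1,2,6} \draw[black!20] (\x,0)--(\x,4);
  \foreach \y in {0,1,3,4} \draw[black!20] (0,\y)--(6,\y);
  \draw[very thick] (6,3)--(0,3)--(0,0)--(6,0)--(6,4) (1,0)--(1,3) (1,1)--(6,1);
  \fill (0,0) circle (3.5pt) node[above left] {$a_1$};
  \fill (2,3) circle (3.5pt) node[above left] {$a_2$};
  \fill (6,4) circle (3.5pt) node[above left] {$a_3$};
  \draw[fill=white] (1,1) circle (3.5pt) node[above left] {$z$};
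  \node[above] at (4,3) {$e_*$};
 \end{scope}
\end{tikzpicture}
\caption{The subgraph $H$ in Lemma~\ref{lem:regular}, with dashed hooks
(left), and in Lemma~\ref{lem:triple} (right). Black vertices belong to
$A_j$ and white vertices to $A_{<j}$.}
\label{fig:grid}
\end{figure}

\subsection{A triple second eigenvalue}
Now three points must share a single point of lower energy. One of the
cancelling walks has to turn back, and we pay for its detour with the
margin of a very long edge.

\begin{lemma}\label{lem:triple}
If $m_2=3$, the base lengths can be chosen so that
Proposition~\ref{prop:grid} holds for $j=2$.
\end{lemma}

\begin{proof}
\step{Step 1: the lengths.}
Write $A_1=\{z\}$ with $z=(s,s)$, and $A_2=\{a_1,a_2,a_3\}$ with
$a_i=(p_i,p_i)$, where $p_1<s<p_2<p_3$. Choose integers $K,K'$ with
\[
 \delta K>2N,\qquad \delta K'>2(K+2N).
\]
Put $Y_s=K$ and $X_{p_2}=K'$, and let all other base lengths be $1$.
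Then $\Delta=d(z,a_2)<K+2N$.

Let $H$ be the union of six paths with one corner each. Four of them go
right and then up: $\sigma_1$ from $a_1$ to $z$, $\sigma_3$ from $z$ to
$a_3$, $\pi_{13}$ from $a_1$ to $a_3$, and $\pi_{23}$ from $a_2$ to
$a_3$. Two go up and then right: $\sigma_2$ from $z$ to $a_2$, and
$\pi_{12}$ from $a_1$ to $a_2$. Let $e_*$ be the first edge of
$\pi_{23}$, and put
\[
 \ell_{e_*}=K'+2\Delta,\qquad
 \ell_e=n_e\ \text{ on }H\setminus\{e_*\},\qquad
 \ell_e=(1+\delta)n_e\ \text{ off }H.
\]
These lengths lie in the required intervals.

\step{Step 2: the pairs containing $a_1$.}
As before, the shortest allowed walks are the allowed increasing paths
in $H\setminus\{e_*\}$. Hence
\[
 \Pi_{a_1a_2}=\{\pi_{12},\sigma_1\sigma_2\},\qquad
 \Pi_{a_1a_3}=\{\pi_{13},\sigma_1\sigma_3\}.
\]

\step{Step 3: the remaining pair.}
Both $\pi_{23}$ and $\sigma_2^{-1}\sigma_3$ have length
$L=d(a_2,a_3)+2\Delta$. Let $\pi$ be any walk from $a_2$ to $a_3$ of
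length at most $L$, and consider its first edge between the columns
$p_2$ and $p_2+1$. This edge lies in $H$, since otherwise the length
would be at least $d(a_2,a_3)+\delta K'>L$. If it is $e_*$, then $\pi$
must be an increasing path in $H$, and so $\pi=\pi_{23}$.

Otherwise the edge lies in the row $p_1$ or $s$. Before reaching it,
$\pi$ must descend from $(t,s+1)$ to $v=(t,s)$ for some $t\leq p_2$. The
base length of $\pi$ is at least
\[
 d(a_2,v)+d(v,a_3)=L+2(s-t).
\]
If the descending edge were not in $H$, it would add $\delta K>2N$ to
the length, which would then exceed $L$. So $t\in\{p_1,s\}$, and the
last display forces $t=s$. Thus $v=z$, and both parts of $\pi$ are
$d$-geodesics in $H\setminus\{e_*\}$. We conclude that
\[
 \Pi_{a_2a_3}=\{\pi_{23},\sigma_2^{-1}\sigma_3\}.
\]

\step{Step 4: cancellation and the Jacobian.}
In each of the three sets, the first walk has sign $+1$ and the second
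has sign $-1$. Let $\cK$ consist of the first edge of $\pi_{12}$, the
edge of $\pi_{13}$ between the columns $p_2$ and $p_2+1$, and $e_*$.
Each of these edges lies on just one of the six shortest walks, so the
Jacobian is the identity matrix.
\end{proof}

\section{The assembly theorem}\label{sec:assembly}

A \emph{Schr\"odinger matrix} on a graph is a symmetric matrix, indexed
by the vertices, whose off-diagonal entries are negative on edges and
zero elsewhere.

\begin{theorem}\label{thm:assembly}
There are a finite connected planar graph $G$, a closed ball $B$ and a
continuous family $M(\xi)$, $\xi\in B$, of Schr\"odinger matrices on $G$
such that the family $(M(\xi)-E_j)_{1\leq j\leq r}$ is stable.
\end{theorem}

\begin{proof}
\step{Step 1: the parameters.}
Denote by $\ell_{e,j}$, $\cK_j$ and $P^j_{ab}$ the objects of
Proposition~\ref{prop:grid} for the index $j$. The parameter $\xi$
consists of a number $x_a$ for each diagonal vertex $a$, and a weight
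$w_{e,j}$ for each $j$ and each $e\in\cK_j$. For $e\notin\cK_j$ we put
$w_{e,j}=1$. The map
\[
 F(\xi)=\Bigl((x_a)_a,\ \bigl(P^j_{ab}(w_{\cdot,j})\bigr)_{j,\{a,b\}\subset A_j}\Bigr)
\]
vanishes at $\xi_0=(0,\mathbf1)$, and $DF(\xi_0)$ is invertible by
\eqref{eq:cancel}. Choose $B$ and $\eta$ as in Lemma~\ref{lem:brouwer}.
Take $B$ so small that the weights are at least $1/2$ and each $|x_a|$
is less than half of every difference $E_{i+1}-E_i$.

\step{Step 2: the matrix.}
For a vertex $v$ of $\Gamma$ put $D_v=E_i+x_v$ if $v\in A_i$, and
$D_v=E_r+1$ if $v$ is off the diagonal. Put
$\theta_{v,j}=|D_v-E_j|$ for $v\notin A_j$, and $\theta_{v,j}=1$ for
$v\in A_j$. These numbers are bounded above and away from zero.

Let $T$ be a large integer. Replace each edge $e=vv'$ of $\Gamma$ by a
chain from Lemma~\ref{lem:chain}, with $n=Tn_e$ and with transmissions
\begin{equation}\label{eq:transmission}
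 t_e(E_j)=e^{-T\gamma_j\ell_{e,j}}\,w_{e,j}\sqrt{\theta_{v,j}\theta_{v',j}}
 \qquad(1\leq j\leq r).
\end{equation}
This requires $y_j=\gamma_j(\ell_{e,j}/n_e-1)+O(1/T)$, which lies in
$[-c_0,c_0]$ for large $T$ by \eqref{eq:delta}. With the diagonal
entries $D_v$ at the vertices of $\Gamma$, we obtain a Schr\"odinger
matrix $M_T(\xi)$ which depends continuously on $\xi$. Its graph $G_T$
is a subdivision of $\Gamma$, and so is connected and planar.

\step{Step 3: the Schur complements.}
All estimates in this step are uniform in $\xi$. Fix $j$ and eliminate
the chains from $M_T(\xi)-E_j$. The eliminated block is positive
definite. What remains is a matrix on $\Gamma$ with entries $-t_e(E_j)$
on the edges and $D_v-E_j+O(e^{-T})$ on the diagonal. For $v\notin A_j$,
the number $D_v-E_j$ is negative exactly when $v\in A_{<j}$. The
transmissions tend to zero as $T\to\infty$. For large $T$, the block of
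$M_T(\xi)-E_j$ indexed by the complement of $A_j$ is therefore
invertible and has index $k_j-1$.

Let $S^j$ be the Schur complement on $A_j$. Then $S^j_{aa}=x_a+o(1)$.
For $a\neq b$, the Neumann series gives
\[
 -S^j_{ab}=\sum_\pi\ \prod_{e\in\pi}t_e(E_j)
   \prod_{v\in\operatorname{int}\pi}\frac1{D_v-E_j+O(e^{-T})},
\]
where $\pi$ runs over the allowed walks from $a$ to $b$, and edges and
interior vertices are counted with repetition. By
\eqref{eq:transmission}, a walk with $n$ edges and length $\ell_j(\pi)$
contributes
\[
 e^{-T\gamma_j\ell_j(\pi)}\,\bigl(1+O(e^{-T})\bigr)^n\,
 \sgn\pi\prod_{e\in\pi}w_{e,j}.
\]
Let $L^j_{ab}$ be the length of a shortest allowed walk. There are at
most $4^n$ walks with $n$ edges, and each has length at least $n$. So
the walks with more than $L^j_{ab}+1$ edges contribute
$o(e^{-T\gamma_jL^j_{ab}})$ in total. The same is true of the finitely
many other walks that are not shortest. Consequently
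\begin{equation}\label{eq:FT}
 F_T(\xi):=\Bigl((S^j_{aa})_{j,a\in A_j},\
   \bigl(-e^{T\gamma_jL^j_{ab}}S^j_{ab}\bigr)_{j,\{a,b\}\subset A_j}\Bigr)
 \longrightarrow F(\xi)
\end{equation}
uniformly on $B$.

\step{Step 4: stability.}
Fix a large $T$ with $|F_T-F|<\eta/2$, and put $G=G_T$ and $M=M_T$. Let
$R'_j$ be continuous and sufficiently close to $M-E_j$, uniformly on
$B$. The block of $R'_j$ indexed by the complement of $A_j$ is still
invertible with index $k_j-1$. Form a map $\widetilde F$ from the Schur
complements of the $R'_j$, by the formula in \eqref{eq:FT}. As $T$ is
fixed, we may assume that $|\widetilde F-F_T|<\eta/2$.
By Lemma~\ref{lem:brouwer}, $\widetilde F$ has a zero. There all the
Schur complements vanish, which gives \eqref{eq:target}.
\end{proof}

\section{Thin planar networks}\label{sec:networks}

We now replace the vertices of $G$ by junctions and its edges by thin
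strips. The graph and the family $M(\xi)$ are fixed. Let $\tau(\xi)$ be
the lowest eigenvalue of $M(\xi)$. By the Perron--Frobenius theorem it
is simple and has a positive eigenvector $\phi=\phi(\xi)$. We normalize
$|\phi|$ to be a small constant, so that $\phi$ is continuous in $\xi$.
For an edge $e=vv'$ put $c_e=-M_{vv'}\phi_v\phi_{v'}>0$. Evaluating the
form of $M-E_j$ on the vector $(\phi_vf_v)_v$ gives
\begin{equation}\label{eq:Q}
 Q_j(f)=\sum_{e=vv'}c_e(f_v-f_{v'})^2-(E_j-\tau)\sum_v\phi_v^2f_v^2.
\end{equation}
The family $(Q_j)$ is congruent to $(M-E_j)$, and hence is stable.

\begin{proposition}\label{prop:network}
There are bounded connected domains $\Omega_\xi$, $\xi\in B$, with
$\overline{\Omega_\xi}\subset\D$ and with smooth boundaries depending
continuously on $\xi$ in $C^\infty$, and there are disjoint closed disks
$B_v$ contained in every $\Omega_\xi$, with the following property. Let
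$(\cL u)_v$ be the mean of $u$ over $B_v$. Then the forms
\begin{equation}\label{eq:neumann-form}
 \q_{\xi,j}(u)=\int_{\Omega_\xi}\bigl(|\nabla u|^2-(E_j-\tau(\xi))u^2\bigr),
 \qquad u\in H^1(\Omega_\xi),
\end{equation}
are coercive on $\ker\cL$, and their reduced forms make a stable family.
\end{proposition}

\begin{proof}
\step{Step 1: junctions and strips.}
Draw $G$ in the plane with straight edges, using F\'ary's theorem
\cite{Fary}. For a vertex $v$, intersect the half-planes
$\{x:x\cdot\vartheta<1\}$, where $\vartheta$ runs over the unit
directions of the edges at $v$ and the four coordinate directions. Each
point $\vartheta$ lies inside a side of this polygon which is
perpendicular to $\vartheta$. Round the corners and rescale to area one.
Call the resulting smooth convex domain $J_v^0$.

The junction at $v$ is $J_v=v+\phi_vJ_v^0$, of area $\phi_v^2$. If
$|\phi|$ is small enough, the closed junctions are disjoint and each of
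them meets only its own edges. Fix a closed disk $B_v$ which lies in
$J_v$ for all $\xi$.

Let $L_e$ be the length of the part of $e$ between its two junctions.
Along it place a rectangle of length $L_e$ and width
$b_e=\varepsilon c_eL_e$. For small $\varepsilon$ these rectangles are
disjoint, and their ends, the \emph{ports}, lie in straight parts of the
junction boundaries. Fill in each re-entrant corner, inside a square of
side $b_e$, with a scaled copy of one fixed smooth profile. The result
is a smooth connected domain $U=U_{\varepsilon,\xi}$. Below, constants
do not depend on $\varepsilon$ or $\xi$.

\step{Step 2: cut at the ports.}
For $u\in H^1(U)$ put $f=\cL u$ and
$\cE=\varepsilon^{-1}\int_U|\nabla u|^2$. The Poincar\'e inequality on
$J_v$ gives
\[
 \|u-f_v\|_{H^1(J_v)}^2\leq C\varepsilon\cE.
\]
Let $u_{v,e}$ be the mean of $u$ over the port of $e$ at $v$.
H\"older's inequality and the trace embedding
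$H^1(J_v)\to L^4(\partial J_v)$ yield
\[
 |u_{v,e}-f_v|^2\leq Cb_e^{-1/2}\varepsilon\cE\leq C\varepsilon^{1/2}\cE.
\]
By the Cauchy--Schwarz inequality, the integral of $|\nabla u|^2$ over
the rectangle of $e=vv'$ is at least
$\varepsilon c_e(u_{v,e}-u_{v',e})^2$. It follows that
\begin{equation}\label{eq:energy}
 \sum_{e=vv'}c_e(f_v-f_{v'})^2\leq\cE+C\varepsilon^{1/4}(\cE+|f|^2).
\end{equation}

Integration along a rectangle bounds the integral of $u^2$ over it by
$C(b_eu_{v,e}^2+\varepsilon\cE)$. The same bound holds for the filled
corners. Indeed, the part of $U$ in the square of side $4b_e$ centered
at a port is a scaled copy of a fixed Lipschitz domain, to which the
Poincar\'e inequality applies. Adding the junctions, we get
\begin{equation}\label{eq:mass}
 \Bigl|\int_Uu^2-\sum_v\phi_v^2f_v^2\Bigr|
 \leq C\varepsilon^{1/2}(\cE+|f|^2).
\end{equation}

\step{Step 3: the reduced forms.}
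Consider the form $\cE-(E_j-\tau)\int_Uu^2$. By \eqref{eq:mass} it is
coercive on $\ker\cL$ for small $\varepsilon$. By \eqref{eq:energy} and
\eqref{eq:mass} it is at least $Q_j(f)-C\varepsilon^{1/4}|f|^2$.

Conversely, given $f$, let $u=f_v$ on $J_v$, on its filled corners, and
on each adjacent rectangle within distance $b_e$ of the port. Extend $u$
linearly along the rest of the rectangles. For this function the form
equals $Q_j(f)+O(\varepsilon)|f|^2$. So the reduced forms converge to
$Q_j$ as $\varepsilon\to0$, uniformly in $\xi$.

For fixed $\varepsilon$ they are continuous in $\xi$. This is because
domains with nearby parameters are related by diffeomorphisms which are
$C^1$-close to the identity and fix the disks $B_v$ pointwise. The
reduced forms are therefore stable for small $\varepsilon$.

Finally, let $\Omega_\xi=\sqrt\varepsilon\,U_{\varepsilon,\xi}$, and
dilate the disks $B_v$ as well. The form \eqref{eq:neumann-form} becomes
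$\varepsilon$ times the form just considered, and
$\overline{\Omega_\xi}\subset\D$ if $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neumann}]
Necessity was explained in the introduction. For sufficiency, let
$E_1=0$. By Proposition~\ref{prop:network} there is $\xi$ such that
$\q_{\xi,j}$ has type $(k_j-1,m_j)$ for every $j$. Thus
\[
 \mu_k(\Omega_\xi)=\nu_k-\tau(\xi)\quad(1\leq k\leq N),\qquad
 \mu_{N+1}(\Omega_\xi)>\nu_N-\tau(\xi).
\]
Since $\mu_1(\Omega_\xi)=0=\nu_1$, we have $\tau(\xi)=0$.
\end{proof}

\section{Perforated disks}\label{sec:perforated}

We prove Theorem~\ref{thm:dirichlet} by two further approximations of
the stable family. The Neumann boundary is first replaced by a
potential, and the potential is then replaced by small holes. The disks
$B_v$ and the map $\cL$ are those of Proposition~\ref{prop:network}.

\subsection{From a boundary to a potential}

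\begin{lemma}\label{lem:potential}
There is a continuous family $W_\xi\in C(\overline\D)$ such that the
forms
\begin{equation}\label{eq:schrodinger}
 \int_\D\bigl(|\nabla u|^2+(W_\xi-E_j)u^2\bigr),\qquad u\in H_0^1(\D),
\end{equation}
are coercive on $\ker\cL$ and their reduced forms make a stable family.
\end{lemma}

\begin{proof}
\step{Step 1: a weight with little mass outside $\Omega_\xi$.}
Write $\Omega=\Omega_\xi$ and $O=\D\setminus\overline\Omega$. Let $\psi$
solve $-\Delta\psi=1$ in $O$ with $\psi=0$ on $\partial O$, and extend it
by zero. Then $\psi>0$ in $O$. By Hopf's lemma, $|\nabla\psi|\geq c>0$
in a collar of $\partial\Omega$ in $O$. Since $B$ is compact, the collar
width and all constants below can be taken independent of $\xi$.

Put $\rho=e^{-n\psi}$. For $u\in H_0^1(\D)$, integrating
$\operatorname{div}(\rho u^2\nabla\psi)$ over $O$ gives
\[
 \int_O\rho\,(n|\nabla\psi|^2+1)u^2
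 =\int_{\partial\Omega}|\nabla\psi|u^2+2\int_O\rho u\nabla\psi\cdot\nabla u,
\]
and hence
\[
 \int_O\rho\Bigl(\frac n2|\nabla\psi|^2+1\Bigr)u^2
 \leq C\int_{\partial\Omega}u^2+\frac2n\int_O\rho|\nabla u|^2.
\]
Use this once for $u$, to control the collar. Use it again for $\chi u$,
where $\chi$ is a cutoff that vanishes on $\partial\Omega$ and equals
$1$ outside the collar. With the trace inequality on $\Omega$, we obtain
for large $n$
\begin{equation}\label{eq:outside}
 \int_O\rho u^2\leq\frac Cn
 \Bigl(\|u\|_{H^1(\Omega)}^2+\int_O\rho|\nabla u|^2\Bigr).
\end{equation}

\step{Step 2: the weighted forms.}
By \eqref{eq:outside}, for large $n$,
\[
 \int_\D\rho\bigl(|\nabla u|^2-(E_j-\tau)u^2\bigr)
 \geq\q_{\xi,j}(u|_\Omega)-\frac Cn\|u\|_{H^1(\Omega)}^2
      +\frac12\int_O\rho|\nabla u|^2.
\]
So the weighted form on the left is coercive on $\ker\cL$, and its
reduced form is at least that of $\q_{\xi,j}$ minus $o(1)|f|^2$.

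For the opposite bound, take the minimizer in \eqref{eq:reduced} for
$\q_{\xi,j}$. It solves a Neumann problem whose right side is a linear
combination of the indicator functions of the $B_v$. By elliptic
regularity its $C^1(\overline\Omega)$ norm is at most $C|f|$. Extend it
to a function in $H_0^1(\D)$ with Lipschitz norm at most $C|f|$. The
contribution of $O$ is then at most $C|f|^2\int_O\rho$, which tends to
zero uniformly in $\xi$.

The weight depends continuously on $\xi$ in the supremum norm. Thus the
reduced weighted forms are continuous in $\xi$, and they are stable once
$n$ is fixed large enough.

\step{Step 3: remove the weight.}
Replace $\rho$ by a mollification $\widetilde\rho$ at a small fixed
scale. The forms change arbitrarily little in norm, so coercivity and
stability persist. We still have $\widetilde\rho=1$ on the disks $B_v$.
The substitution $u\mapsto\widetilde\rho^{\,1/2}u$ therefore preserves
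$\cL$. It turns the weighted forms into \eqref{eq:schrodinger}, with
\[
 W_\xi=\widetilde\rho^{\,-1/2}\Delta\widetilde\rho^{\,1/2}+\tau(\xi).\qedhere
\]
\end{proof}

\subsection{From a potential to holes}
Let $\Lambda$ be any number such that $V_\xi=W_\xi+\Lambda\geq1$ for all
$\xi$. Consider the closed squares of a lattice of mesh $h$ that are
contained in $\D$. At the center $x$ of each, remove the closed disk of
radius
\[
 r_x=\frac h2\exp\Bigl(-\frac{2\pi}{h^2V_\xi(x)}\Bigr).
\]
Call the remaining domain $\D_{h,\xi}$. Functions in $H_0^1(\D_{h,\xi})$
are extended by zero.

\begin{lemma}\label{lem:holes}
Let $h\to0$ and $\xi_h\to\xi$ along a sequence.
\begin{enumerate}
\item If $u_h\in H_0^1(\D_{h,\xi_h})$ converge weakly to $u$ in
$H_0^1(\D)$, then
\[
 \liminf\int_\D|\nabla u_h|^2\geq\int_\D(|\nabla u|^2+V_\xi u^2).
\]
\item For every $u\in C_c^\infty(\D)$ there are such $u_h$ for which
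$\int_\D|\nabla u_h|^2$ converges to the right side.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar u_x(s)$ be the mean of $u_h$ on the circle of radius $s$ about
$x$, and put $\alpha_x=\bar u_x(h/2)$. In each disk of radius $h/2$
about a center $x$, replace $u_h$ by
$u_h-\bar u_x(|\cdot-x|)+\alpha_x$. Call the new function
$\widetilde u_h$; it belongs to $H_0^1(\D)$. The radial and nonradial
parts have orthogonal gradients, and $\bar u_x(r_x)=0$. The annulus
between the radii $r_x$ and $h/2$ has capacity $h^2V_{\xi_h}(x)$. Hence
\[
 \int_\D|\nabla u_h|^2\geq\int_\D|\nabla\widetilde u_h|^2
   +\sum_xh^2V_{\xi_h}(x)\alpha_x^2.
\]
On each square, the Poincar\'e inequality bounds the $L^2$ norm of
$u_h-\alpha_x$ by $Ch$ times that of $\nabla u_h$. It follows that
$\widetilde u_h\to u$ in $L^2$ and that the sum tends to
$\int_\D V_\xi u^2$. Weak lower semicontinuity proves (1).

For (2), let $\chi_h$ be zero in the holes, harmonic in the annuli, and
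one elsewhere. Each annulus carries the energy $h^2V_{\xi_h}(x)$. Thus
$|\nabla\chi_h|^2$ converges weakly to $V_\xi$ as a measure, while
$\chi_h\to1$ strongly in $L^2$ and $\nabla\chi_h\to0$ weakly in $L^2$.
The functions $u_h=\chi_hu$ have the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dirichlet}]
Consider on $H_0^1(\D_{h,\xi})$ the forms
\begin{equation}\label{eq:perforated}
 \int\bigl(|\nabla u|^2-(E_j+\Lambda)u^2\bigr).
\end{equation}
We claim that they are coercive on $\ker\cL$ for small $h$, and that
their reduced forms converge uniformly to those of
\eqref{eq:schrodinger}. Since $B$ is compact, it suffices to argue along
sequences $h\to0$, $\xi_h\to\xi$.

There is no sequence with $\|u_h\|_{L^2}=1$ and $\cL u_h\to0$ on which
\eqref{eq:perforated} has nonpositive upper limit. Such a sequence would
be bounded in $H_0^1(\D)$. By Rellich's theorem and
Lemma~\ref{lem:holes}(1), a subsequential limit would contradict the
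coercivity in Lemma~\ref{lem:potential}. So \eqref{eq:perforated} is
positive definite on $\ker\cL$ for small $h$, and hence coercive there
by Rellich's theorem. Normalizing shows in the same way that functions
on which $\cL$ is bounded and \eqref{eq:perforated} is bounded above
stay bounded in $H_0^1(\D)$.

Now fix $f$. Approximate the minimizer for \eqref{eq:schrodinger} by
functions in $C_c^\infty(\D)$ with $\cL u=f$, and apply
Lemma~\ref{lem:holes}(2). The constraint $\cL u_h=f$ is restored by
adding $o(1)$ multiples of the sequences associated with fixed test
functions whose images under $\cL$ form a basis. This gives the upper
limit for the reduced forms at $f$. The minimizers for
\eqref{eq:perforated} are then bounded, and Lemma~\ref{lem:holes}(1)
gives the lower limit. The claim follows.

For fixed $h$ the radii $r_x$ depend continuously on $\xi$. After
pulling back by diffeomorphisms close to the identity, so do the forms
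and the map $\cL$, and therefore so do the reduced forms. By
Lemma~\ref{lem:potential} they make a stable family when $h$ is small.
Hence there is $\xi$ for which \eqref{eq:perforated} has type
$(k_j-1,m_j)$ for every $j$. The domain $\Omega=\D_{h,\xi}$ has the
required eigenvalues.
\end{proof}

\end{document}
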